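\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\vf}{\varphi}
\newcommand{\s}{\sigma}
\renewcommand{\r}{\rho}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\se}{\subseteq}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\llb}{\llbracket}
\newcommand{\rrb}{\rrbracket}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\LL}{\mathfrak{L}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\title[The restricted Burnside problem for Moufang loops]{The restricted Burnside problem for Moufang loops of arbitrary exponent}
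\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for all $m$ and $e$, there are only finitely many finite $m$-generated Moufang loops of exponent $e$. The main step is the case where $e$ is a power of $2$. It rests on a new filtration of groups with triality and on sandwich elements in a $3$-graded Lie algebra.

{\sc Keywords:} Moufang loops, groups with triality, restricted Burnside problem, sandwiches

{\sc MSC2020:} 20N05, 20F50, 20F40, 17B60
\end{abstract}
\maketitle

\section{Introduction}

The {\em restricted Burnside problem} for a class of loops asks whether the order of a finite loop in the class is bounded in terms of its exponent and its number of generators. For groups, the answer is positive by Zelmanov's theorem \cite{z1,z2} and the Hall--Higman reduction \cite{hh}. For Moufang loops, prime exponents were treated by Grishkov \cite{gri} and Nagy \cite{nag}. Grishkov, Sabinina and Zelmanov \cite{gsz} solved the problem for exponents $p^s$ with $p\ge5$. Their proof uses the structure theory of Malcev algebras and does not apply in characteristics $2$ and $3$. We solve the problem in general.

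\begin{thm}\label{main}
For all positive integers $m$ and $e$, there are only finitely many finite $m$-generated Moufang loops of exponent $e$, up to isomorphism.
\end{thm}

\begin{cor}\label{var}
A residually finite Moufang loop of finite exponent is locally finite. The locally finite Moufang loops of exponent $e$ form a variety.
\end{cor}

As in \cite{gz_mult,gsz}, we work in a group with triality. The main difficulty is the prime $2$. Here the associator in the graded algebra of a loop is not determined by the commutator, so Zelmanov's theorem on Lie algebras does not apply directly. In Section \ref{filt}, we introduce a filtration in which a commutator raises the degree by one more than usual. Conjugation by a generator then gives an operator that behaves like the quadratic operator of a Jordan pair. In Section \ref{two}, we use these operators to show that squares are sandwiches modulo the commutator bracket. It follows that the Lie algebra of the subloop generated by squares is finitely generated as a restricted algebra, and Zelmanov's theorem becomes applicable.

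For the prime $3$, we filter the group together with its triality automorphism of order $3$ (Section \ref{three}). Finally, in Section \ref{red}, we reduce an arbitrary exponent to prime powers. This step exploits the restrictions that triality places on modules, an instance of which is the bound on the rank in \cite[Section 5]{gz_mult}. It depends on the classification of finite simple groups. We obtain no explicit bound on the order.

\section{Preliminaries}

In a group, $[x,y]=x^{-1}y^{-1}xy$, and longer commutators are left-normed. A loop has {\em exponent} $e$ if it satisfies $x^e=1$; we do not require $e$ to be minimal. A loop $(M,.)$ is {\em Moufang} if it satisfies $(x.y).(z.x)=(x.(y.z)).x$. Any two of its elements generate a group. We write $\llb a,b\rrb$ for the commutator in $M$, and $R_{a,b}$ for the inner mapping $R_aR_bR_{a.b}^{-1}$. Our reference for loops is \cite{bru}.

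Let $S=\la\r,\s\mid\r^3=\s^2=(\r\s)^2=1\ra$ act on a group $G$, and put $\M(G)=\{g^{-1}g^\s\mid g\in G\}$. The group $G$ has {\em triality} if $aa^\r a^{\r^2}=1$ for all $a\in\M(G)$. In this case $\M(G)$ is a Moufang loop under $a.b=a^{-\r}ba^{-\r^2}$. Every finite Moufang loop has the form $\M(G)$ with $G$ finite and $G=[G,S]$, see \cite{dor}. An {\em $S$-subgroup} is an $S$-invariant subgroup. Whenever $G$ has triality, we write
$$M=\M(G),\qquad H=C_G(\s),\qquad \vf(g)=g^{-\r}g^{\r^2}.$$

\begin{lem}\label{tri} Let $G$ be a group with triality and let $a,b\in M$.
\begin{enumerate}
\item[$(i)$] $a^\s=a^{-1}$, and $a,a^\r,a^{\r^2}$ pairwise commute. The powers of $a$ in $M$ and in $G$ coincide.
\item[$(ii)$] $a.b=b^{-\r^2}ab^{-\r}=ab\,[b,a^{-\r^2}]$.
\item[$(iii)$] $\vf(a)\in H$, and $H$ leaves $M$ invariant under conjugation.
\item[$(iv)$] The element $k=[a^\r,b^{-\r^2}]$ lies in $H$, acts on $M$ as $R_{a,b}$, and satisfies $\vf(k)=\llb a,b\rrb$.
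\item[$(v)$] $[G,S]=\la M,M^\r\ra$. For a subloop $P$, the group $\la P,P^\r\ra$ is an $S$-subgroup with loop $P$.
\item[$(vi)$] If $X$ is a normal $S$-subgroup, then $\M(X)=M\cap X$, and this is the kernel of $M\to\M(G/X)$.
\end{enumerate}
\end{lem}
\begin{proof} For $(i)$--$(v)$, see \cite{gz_tri}, \cite[Lemma 1]{gz_mult} and \cite[Lemmas 2, 7]{gz_syl}. The last expression in $(ii)$ comes from $a=a^{-\r}a^{-\r^2}$. Item $(vi)$ holds because $a=g^{-1}g^\s$ for $g=a^\r$.
\end{proof}

Operators on Lie algebras are written on the left. An element $c$ of a Lie algebra $L$ is a {\em sandwich} if $(\ad c)^2=0$ and $(\ad c)(\ad y)(\ad c)=0$ for all $y\in L$. Given the first condition, the second one says that $[c,L]$ is abelian, and it is automatic in characteristic other than $2$. We will use the following known results.

\begin{thm}\label{known}\leavevmode
\begin{enumerate}
\item[$(i)$] {\rm\cite{z1,z2,hh}} The order of a finite $m$-generated group of exponent $e$ is bounded in terms of $m$ and $e$.
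\item[$(ii)$] {\rm\cite{gsz}} The same holds for Moufang loops of exponent $p^s$, where $p\ge5$ is prime.
\item[$(iii)$] {\rm\cite[Theorem 1.1]{z3}} A Lie algebra over a field is nilpotent if it satisfies a polynomial identity and has a finite generating set all of whose iterated commutators, including the generators, are ad-nilpotent.
\item[$(iv)$] {\rm\cite{kz}} A Lie algebra over a field that is generated by finitely many sandwiches is nilpotent.
\item[$(v)$] {\rm(Bruck--Slaby, \cite[Chapter VIII]{bru})} In a commutative Moufang loop with three generators, the associator subloop is central.
\item[$(vi)$] {\rm\cite{dor,lie}, see \cite[Lemma 4]{gz_syl}.} Let a finite group $W$ with triality be the direct product of one $S$-orbit of nonabelian simple groups. Then either $W$ is simple with trivial action; or $W=T\times T\times T$ with $S$ permuting the coordinates; or $W\cong P\Omega_8^+(q)$ and $\M(W)$ is the Paige loop $M(q)$.
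\end{enumerate}
\end{thm}

An {\em $N_p$-series} of a group $G$ is a chain $G=G_1\ge G_2\ge\cdots$ with $[G_i,G_j]\le G_{i+j}$ and $G_i^p\le G_{pi}$. It gives a restricted Lie algebra $\gr G=\bigoplus G_n/G_{n+1}$ over $\FF_p$. Filter $\FF_pG$ by giving $g-1$ weight at least $n$ for $g\in G_n$. By a theorem of Lazard, $g\mapsto g-1$ induces an embedding of $\gr G$ into $\gr\FF_pG$, see \cite{laz} and \cite[Chapter III]{pas}.

\section{Auxiliary results}

\begin{lem}\label{span}
Let $B$ be a unital graded associative algebra generated by finitely many homogeneous elements of positive degree. Let $J$ be a graded subspace of its positive part with $\dim B/JB<\infty$. Then $B=\sum_{k\ge0}(J')^kB'$ for some finite-dimensional subspaces $J'\se J$ and $B'\se B$.
\end{lem}
\begin{proof}
Let the generators have degree at most $c$, and let $B_n\se JB$ for $n\ge N\ge1$. For such $n$, we have
$$B_n=\sum_{N\le j<N+c}B_jB_{n-j}\se\sum_{0<i<N+c}J_iB_{n-i}.$$
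Take $J'=\sum_{i<N+c}J_i$ and $B'=\sum_{n<N}B_n$, and use induction on $n$.
\end{proof}

We linearize identities by means of the following version of the collection process; the groups involved are analogs of the cube groups of Host and Kra \cite{hk}. Let $(G_n)$ be an $N_p$-series of $G$ and let $n_1,\dots,n_l\ge1$. For a nonempty $U\se\{1,\dots,l\}$, put $n(U)=\sum_{i\in U}n_i$. For $g\in G$, let $g^{(U)}$ be the $G$-valued function on subsets $T\se\{1,\dots,l\}$ that equals $g$ if $U\se T$ and equals $1$ otherwise. For $\varepsilon=0,1$, let $\Gamma_\varepsilon$ be the group generated by all $g^{(U)}$ with $g\in G_{n(U)+\varepsilon}$. Fix a linear order on the sets $U$ that extends inclusion.

\begin{lem}\label{cube}
The group $\Gamma_1$ is normal in $\Gamma_0$. Every element of $\Gamma_\varepsilon$ is uniquely an ordered product $\prod_Ug_U^{(U)}$ with $g_U\in G_{n(U)+\varepsilon}$.
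\end{lem}
\begin{proof}
We have $[g^{(U)},h^{(U')}]=[g,h]^{(U\cup U')}$ and $n(U)+n(U')\ge n(U\cup U')$. Hence $\Gamma_1$ is normal, and so is the subgroup of $\Gamma_\varepsilon$ generated by the factors from any final segment of the order. This gives the factorization. The $g_U$ are recovered successively from the values at $T=U$.
\end{proof}

\begin{lem}\label{engel}
Let $G$ be a group with triality whose loop has exponent $q=p^s$. Let $(G_n)$ be an $S$-invariant $N_p$-series of $G$, and let $(H_n)$ be an $N_p$-series of $H$ such that $H\cap G_n\le H_n$ and $\vf(M\cap G_n)\se H_{n+1}$. For $i=1,\dots,q$, let $a_i\in M\cap G_{n_i}$ with $n_i\ge3$, and let $t_i$ be the image of $\vf(a_i)$ in $H_{n_i+1}/H_{n_i+2}$. Then, on $\gr H$,
$$\sum_{\pi\in\Sym(q)}\ad t_{\pi(1)}\cdots\ad t_{\pi(q)}=0.$$
\end{lem}
\begin{proof}
Take $l=q$. The group $\Gamma_0$ has triality. Let $\alpha$ be the left-normed product of the elements $a_i^{(\{i\})}$ in $\M(\Gamma_0)$, and write $f=\vf(\alpha)=\prod g_U^{(U)}$. The values of $f$ lie in $\vf(M)\se H$. Hence $g_U\in H\cap G_{n(U)}$ by induction on $U$. Also, $g_{\{i\}}=\vf(a_i)$. Thus $y_U=g_U-1\in\FF_pH$ has weight at least $n(U)+1$ if $|U|=1$, and at least $n(U)$ in general.

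Since $\vf(a)^q=\vf(a^q)=1$ for $a\in M$, we have
$$\Big(\prod_{U\se T}(1+y_U)-1\Big)^q=f(T)^q-1=0.$$
Take the alternating sum over all $T$. Only monomials $y_{U_1}\cdots y_{U_k}$ with $k\ge q$ and $\bigcup U_j=\{1,\dots,q\}$ remain. Put $c=\sum(|U_j|-1)$. Such a monomial contains $c+k-q$ repetitions of indices and at least $k-c$ singletons. Its weight is therefore at least
$$\sum n_i+3(c+k-q)+(k-c)=\sum(n_i+1)+2c+4(k-q).$$
The terms of weight $\sum(n_i+1)$ give $\sum_\pi t_{\pi(1)}\cdots t_{\pi(q)}=0$ in $\gr\FF_pH$. The claim now follows from the linearization of $(\ad y)^q=\ad(y^q)$.
\end{proof}

Fix $m$ and a power $q$ of $p$. Consider all finite $p$-groups with triality whose loop has exponent $q$ and which are generated by marked loop elements $x_1,\dots,x_m$ together with $x_1^\r,\dots,x_m^\r$. Let $G(m,q)$ be the closed subgroup of their Cartesian product generated by the diagonal elements $x_i$ and $x_i^\r$. This is a pro-$p$ group with triality that maps onto each factor, and its loop has exponent $q$. We will show that this loop is finite for $p=2,3$. Subgroups of pro-$p$ groups are understood to be closed, and generation is topological.

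\section{A filtration for $2$-groups with triality}\label{filt}

In this section, $G$ is a pro-$2$ group with triality generated by $x_1,\dots,x_m\in M$ and their images under $\r$. No assumption is made on the exponent. Note that $C_G(\r)\le H$. Indeed, if $\r$ fixes $g$, then it fixes $a=g^{-1}g^\s$, so $a^3=1$ and $a=1$.

Put $G_1=G$. Given $G_1,\dots,G_n$, let $G^*_{n+1}$ be generated by the subgroups $[G_i,G_j]$ with $i+j>n$ and $G_i^2$ with $2i>n$, where $i,j\le n$. Set
$$G_{n+1}=\begin{cases}G^*_{n+1}&\text{if $n$ is odd},\\ G^*_{n+1}[G_n,\r]&\text{if $n$ is even}.\end{cases}$$
By induction, $[G_n,G]G_n^2\le G^*_{n+1}\le G_{n+1}\le G_n$, and we obtain an $N_2$-series of open $S$-subgroups. In a finite quotient of $G$, the series stabilizes at a subgroup $K$ with $K=[K,G]K^2$, as one sees by taking $n$ large and odd. So $K=1$, and hence $\bigcap G_n=1$. Put $L=\gr G=\bigoplus L_n$ and $M_n=M\cap G_n$.

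\begin{lem}\label{par}
If $n$ is even, then $S$ acts trivially on $L_n$. If $n$ is odd, then $1+\r+\r^2$ annihilates $L_n$.
\end{lem}
\begin{proof}
For even $n$, the element $\r$ acts trivially by construction, and then so does $\s$ by triality. For $n=1$, the claim holds on the generators. Let $n\ge3$ be odd. The image of $G_n^*$ in $L_n$ is spanned by the $[L_i,L_j]$ with $i+j=n$. Exactly one of $i,j$ is odd, so $1+\r+\r^2$ annihilates this image by induction. By coprime action, $[G_{n-1},\r]=[G_{n-1},\r,\r]$, so the image of this subgroup lies in $[L_n,\r]$, which is also annihilated.
\end{proof}

Thus $M_n=M_{n+1}$ for even $n$. For odd $n$, the module $L_n$ is a sum of $2$-dimensional irreducible $\FF_2S$-modules. Hence $L_n=V_n\oplus V_n^\r$, where $V_n=C_{L_n}(\s)=[L_n,\s]$. The natural map $M_n\to V_n$ is a surjective homomorphism of loops with kernel $M_{n+2}$. We denote an element $a\in M_n$ and its image by the same letter; the image of $\vf(a)$ in $L_n$ is also $a$. Put
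$$V=\bigoplus_{n\text{ odd}}V_n,\qquad L^0=\bigoplus_{n\text{ even}}L_n.$$
Then $L^0$ acts on $V$, and we write $da=[d,a]$. When we write $a\in M_i$ and $b\in M_j$ below, $i$ and $j$ are odd. In that case $\llb a,b\rrb\in M_{i+j}=M_{i+j+1}$ and $a^2\in M_{2i}=M_{2i+1}$.

\begin{lem}\label{tern}\leavevmode
\begin{enumerate}
\item[$(i)$] $[V,V]=0$, and $D(a,b)=[a,b^\r]=[a,b^{\r^2}]$ is an alternating bilinear map $V\times V\to L^0$.
\item[$(ii)$] The product $(a,b,c)=D(a,b)c$ on $V$ is alternating, and $L^0$ acts by derivations of this product.
\item[$(iii)$] If $a\in M_i$ and $b\in M_j$, then $\vf(a.b)=\vf(a)\vf(b)\gamma$, where $\gamma\in H\cap G_{i+j}$ has image $D(a,b)$ in $L_{i+j}$.
\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ The element $[a,b^\r]$ is fixed by $S$. Applying $\s$ and then $\r$, we get $[a,b^\r]=[a,b^{\r^2}]=[a^\r,b]$. Hence $D$ is symmetric, and $[a,b]=[a,b^\r+b^{\r^2}]=0$. By Lemma \ref{tri}$(i)$, $D(a,a)=0$ for homogeneous $a$, and so for all $a$.

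$(ii)$ The Jacobi identity and $[a,c]=0$ give $[[a,b^\r],c]=[a,[b^\r,c]]$, that is, $(a,b,c)=(b,c,a)$. Also, $[d,D(a,b)]=D(da,b)+D(a,db)$.

$(iii)$ Modulo $G_{i+j+1}$, the elements of $G_{i+j}$ are central and fixed by $S$. By Lemma \ref{tri}$(ii)$, $a.b$ differs from $ab$ by such an element. Hence
$$\vf(a.b)\equiv\vf(ab)=b^{-\r}\vf(a)b^{\r^2}\equiv\vf(a)\vf(b)[b^{-\r},\vf(a)],$$
and the last commutator has image $[b^\r,a]=D(a,b)$.
\end{proof}

\begin{lem}\label{gen}\leavevmode
\begin{enumerate}
\item[$(i)$] The elements $D(a,b)$ generate $L^0$ as a restricted Lie algebra.
\item[$(ii)$] For odd $n\ge3$, the space $V_n$ is spanned by ternary products, by the elements $\llb a,b\rrb$ with $i+j+1=n$, and by the elements $a^2$ with $2i+1=n$, where $a\in M_i$ and $b\in M_j$.
\item[$(iii)$] $V_3$ is spanned by the squares of elements of $M$.
\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ For even $n$, we have $G_n=G_n^*$. So $L_n$ is spanned by brackets and squares of elements of lower degree. For odd $i,j$, we have $[L_i,L_j]=D(V_i,V_j)$. For $a,b\in V_i$, we have $a^{[2]}=b^{[2]}=0$ in $L$, whence $(a+b^\r)^{[2]}=D(a,b)$.

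$(ii)$ Let $N$ be generated by $G_{n+1}$ and the $S$-images of representatives in $M_n$ of the listed elements. This subgroup is normal, and we must show that $N=G_n$. By $(i)$, every $da\in V_n$ is a sum of ternary products, so $G_n^*\le N$. It remains to show that $\r$ acts trivially on the central elementary abelian section $G_{n-1}/N$.

This section is generated by the commutators $[g,h]$ with $g\in G_i$, $h\in G_j$, $i+j=n-1$, and by the squares $g^2$ with $g\in G_i$, $2i=n-1$. Modulo $N$, these elements depend only on the images of $g$ and $h$ in $L_i$ and $L_j$, and the commutators are bilinear. If $i$ is even, they are therefore fixed by $\r$. Let $i$ and $j$ be odd. Since $b=b^\r+b^{\r^2}$ in $V_j$, the commutators are generated by the images under $\la\r\ra$ of $[a^\r,b^{-\r^2}]$ and $[b^\r,a^{-\r^2}]$, where $a\in M_i$ and $b\in M_j$. If $k$ is one of these two elements, then $k^{-\r}k^{\r^2}=\llb a,b\rrb^{\pm1}\in N$ by Lemma \ref{tri}$(iv)$. So $\r$ fixes $kN$. Finally, for $i=j$ we have $(ab^\r)^2\equiv a^2(b^2)^\r[b^\r,a]\equiv[b^\r,a]$ modulo $N$.

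$(iii)$ Factor out $G_4$ and the $S$-images of the squares of elements of $M$. The resulting Moufang loop has exponent $2$, so it is an abelian group. Thus $\llb a,b\rrb$ and $R_{a,b}$ become trivial. The element $k$ of Lemma \ref{tri}$(iv)$ has image $D(a,b)$ in $L_2$, so the ternary products in $V_3$ vanish too. Now apply $(ii)$.
\end{proof}

The commutator of the loop is invisible in $L$. To recover it, we pass to $H$. For even $n\ge 2$, put
$$H_{n-1}=H_n=H\cap G_{n-1}.$$
This is an $N_2$-series of $H$. Indeed, let $k$ and $l$ be even. The images of $H_k$ and $H_l$ in $L_{k-1}$ and $L_{l-1}$ lie in $V$, so $[H_k,H_l]\le H_{k+l}$ by Lemma \ref{tern}$(i)$. Every $h\in H_k$ has the form $\vf(a)g$ with $a\in M_{k-1}$ and $g\in G_k$, whence $h^2\in\vf(a^2)G_{2k-1}=G_{2k-1}$.

Put $\h=\gr H$, so that $\h_n=H_n/H_{n+2}$ for even $n$. By coprime action, every element of $L_n$ with $n$ even has a representative in $C_G(\r)\le H$. In this way, $L^0$ is a restricted subalgebra of $\h$. For $a\in M_i$, let $t(a)$ be the image of $\vf(a)$ in $\h_{i+1}$.

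\begin{lem}\label{hh} Let $a\in M_i$ and $b\in M_j$, let $x,y\in V_1$, and let $d\in L^0$.
\begin{enumerate}
\item[$(i)$] The map $t$ induces an injection $V_i\to\h_{i+1}$, which is linear for $i\ge3$. Also, $t(x+y)=t(x)+t(y)+D(x,y)$.
\item[$(ii)$] $[d,t(a)]=t(da)$ for $i\ge3$, and $[d,t(x)]=t(dx)+D(x,dx)$.
\item[$(iii)$] $t(a)^{[2]}=t(a^2)$.
\item[$(iv)$] $[t(a),t(b)]=t(\llb a,b\rrb)$ if $\max(i,j)\ge3$.
\end{enumerate}
\end{lem}
\begin{proof}
Item $(i)$ follows from Lemma \ref{tern}$(iii)$, and $(iii)$ follows from $\vf(a)^2=\vf(a^2)$.

$(ii)$ Let $d\in L_k$ be represented by $g\in C_G(\r)$, which commutes with $S$. Write $a^g=a.a'$ with $a'\in M_{i+k}$. By Lemma \ref{tri}$(ii)$, the image of $a'$ in $V_{i+k}$ is $da$. Now $\vf(a)^g=\vf(a.a')=\vf(a)\vf(a')\gamma$, where $\gamma\in H\cap G_{2i+k}$ has image $D(a,da)$. The factor $\gamma$ contributes to $\h_{i+k+1}$ only if $i=1$.

$(iv)$ We may assume that $j\ge3$. Write $u=\vf(a)\in H_{i+1}$, $v=\vf(b)\in H_{j+1}$, and $\vf(a.b)=uv\gamma$ with $\gamma\in H_{i+j}$. We calculate modulo $H_{i+j+4}$. The elements $\gamma^2$ and $[\gamma,v]$ vanish by degree. So does $[\gamma,u]$ if $i\ge3$. If $i=1$, then $[\gamma,u]$ vanishes because $[D(a,b),t(a)]=0$ by $(ii)$ and the equality $D(a,b)a=0$. Since $[v,u]$ is central, we get
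$$\vf((a.b)^2)=(uv\gamma)^2\equiv u^2v^2[v,u].$$
In the subgroup of $M$ generated by $a$ and $b$, we have $(a.b)^2=(a^2.b^2).c$, where $c=b^{-1}.\llb b,a\rrb.b$ has the same image as $\llb a,b\rrb$ in $V_{i+j+1}$. As $a^2\in M_{2i+1}$ and $b^2\in M_{2j+1}$, two applications of Lemma \ref{tern}$(iii)$ give $\vf((a.b)^2)\equiv u^2v^2\vf(c)$. Hence $[v,u]\equiv\vf(c)$.
\end{proof}

We identify $V_i$ with $t(V_i)$ for $i\ge3$ and put
$$\g=V_3\oplus V_5\oplus\cdots.$$
By Lemma \ref{hh}, $\g$ is a restricted subalgebra of $\h$ normalized by $L^0$ and by all $t(x)$ with $x\in V_1$. From now on, brackets and squares in $\g$ are those of $\h$.

\section{Loops of exponent $2^s$}\label{two}

We keep the notation of Section \ref{filt}. Let $I$ be the span of $[\g,\g]$ and the squares $a^{[2]}$ of homogeneous elements $a\in\g$. Our aim is to show that $\ov\g=\g/I$ is finite-dimensional.

The subspace $I$ is invariant under $L^0$ and under $\ad t(x)$ for $x\in V_1$. Since the ternary product is alternating, it descends to $\ov V=V_1\oplus\ov\g$, and it takes values in $\ov\g$. Let $A(a,b)$ be the operator $c\mapsto(a,b,c)$ on $\ov V$. For $x\in V_1$, let $Q_x$ be the operator $\ad t(x)$ on $\ov\g$, and let $x^2\in V_3$ be the image of the square of a representative of $x$. This is well defined by Lemma \ref{hh}$(i,iii)$. The following relations are analogs of the identities of a Jordan pair \cite{loo}.

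\begin{lem}\label{jor} Let $x,y\in V_1$, $u\in\ov\g$, $a\in\ov V$, and $d\in A(\ov V,\ov V)$. Then
\begin{enumerate}
\item[$(i)$] $Q_{x+y}=Q_x+Q_y+A(x,y)$, $\ Q_x^2=0$, and $[d,Q_x]=A(x,dx)$ on $\ov\g$;
\item[$(ii)$] $A(Q_xu,a)=Q_xA(u,a)+A(x,u)A(x,a)$ on $\ov V$;
\item[$(iii)$] $d(x^2)=Q_x(dx)$, and so $A(x^2,a)=Q_xA(x,a)$ on $\ov V$.
\end{enumerate}
\end{lem}
\begin{proof}
Item $(i)$ follows from Lemma \ref{hh}$(i)$--$(iii)$, because $\g$ acts trivially on $\ov\g$. For $(ii)$, apply the last relation in $(i)$, with $d=A(a,b)$, to $u$. This gives $(a,b,Q_xu)=Q_x(a,b,u)+(x,(a,b,x),u)$ for all $b\in\ov V$. For $(iii)$, lift $d$ to $L^0$ and calculate in $\h$:
$$[d,t(x)^{[2]}]=[t(x),[t(x),d]]=[t(x),t(dx)+D(x,dx)]=[t(x),t(dx)].$$
The last step uses Lemma \ref{hh}$(ii)$ and $D(x,dx)x=0$.
\end{proof}

Let $B$ be the unital associative algebra of operators on $\ov\g$ generated by the finitely many $Q_x$. It is graded, with $Q_x$ of degree $2$. Let $J$ be the span of the operators $A(a,u)$ with $a\in\ov V$ and $u\in\ov\g$.

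\begin{lem}\label{bb}
We have $\ov\g=BV_3$, and all $A(a,b)$ act on $\ov\g$ as elements of $B$. Regarding $J$ as a subspace of $B$ in this way, we have $\dim B/JB<\infty$.
\end{lem}
\begin{proof}
Put $U=BV_3$. By Lemma \ref{gen}$(iii)$, $U$ is spanned by the elements $Q_{y_1}\cdots Q_{y_k}x^2$. We have $A(V_1,V_1)\se B$ by Lemma \ref{jor}$(i)$. Induction on $k$, using Lemma \ref{jor}$(ii,iii)$, gives first $A(U,V_1)\se B$ and then $A(U,U)\se B$. Thus $V_1+U$ is closed under the ternary product. By Lemmas \ref{gen}$(ii)$ and \ref{hh}, each component of $\ov V$ of degree at least $5$ is spanned by ternary products and elements $Q_xu$. Hence $U=\ov\g$ by induction on the degree.

By Lemma \ref{jor}$(i)$, $[J,Q_x]\se J$, so $JB$ is a two-sided ideal. Moreover, $A(x,y)$ commutes with $Q_x$ and $Q_y$, so $Q_{x+y}^2=0$ gives $[Q_x,Q_y]=A(x,y)^2$. By Lemma \ref{jor}$(iii)$,
$$A(x,y)^2=(Q_{x+y}+Q_x+Q_y)A(x,y)=A((x+y)^2+x^2,y)+A(y^2,x)\in J.$$
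So $B/JB$ is commutative and is generated by finitely many elements with zero square.
\end{proof}

We now use the Tits--Kantor--Koecher construction. Take two copies $\ov\g^+$ and $\ov\g^-$ of $\ov\g$, regard $J$ as a Lie algebra of operators on $\ov V$, and put
$$\LL=\ov\g^-\oplus J\oplus\ov\g^+,\qquad [u^+,v^-]=A(u,v),\quad[d,u^\pm]=(du)^\pm,\quad[u^\pm,v^\pm]=0.$$
This is a Lie algebra by Lemma \ref{tern}$(ii)$, and interchanging $+$ and $-$ is an automorphism of it.

\begin{lem}\label{sand} The Lie algebra $\LL$ is locally nilpotent.\end{lem}
\begin{proof}
We extend scalars to $\FF_4$; the letter $x$ still ranges over the $\FF_2$-space $V_1$. Lemma \ref{jor}$(ii)$ with $a=x$ gives
\begin{equation}\label{comm}
A(x,Q_xu)=Q_xA(x,u).
\end{equation}

First, we show that $z^+$ is a sandwich for $z=x^2$. For $d\in A(\ov V,\ov V)$, Lemma \ref{jor} and (\ref{comm}) give
$$A(z,dz)=Q_xA(x,Q_x(dx))=Q_x^2A(x,dx)=0.$$
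The space $[z^+,\LL]=A(z,\ov\g)+(Jz)^+$ commutes with $z^+$, since the ternary product is alternating. It is abelian, because
$$[A(z,u),A(z,v)]=A(z,A(u,v)z)=0,\qquad A(z,u)dz=A(z,dz)u=0.$$

Next, for $\lambda\in\FF_4$, define an invertible linear map $\theta=\theta(x,\lambda)$ on $\LL$ by
$$\theta u^+=u^+,\qquad\theta d=d+\lambda(dx)^+,\qquad\theta u^-=u^-+\lambda A(x,u)+\lambda^2(Q_xu)^+.$$
We claim that $\theta$ is an automorphism. It is immediate that $\theta$ preserves the brackets inside $J\oplus\ov\g^+$ and the brackets $[u^+,v^-]$. By Lemma \ref{jor}$(i)$,
\begin{align*}
[\theta d,\theta u^-]&=(du)^-+\lambda\big([d,A(x,u)]+A(dx,u)\big)+\lambda^2\big(dQ_xu+(x,u,dx)\big)^+\\
&=(du)^-+\lambda A(x,du)+\lambda^2(Q_xdu)^+=\theta(du)^-.
\end{align*}
Finally,
\begin{align*}
[\theta u^-,\theta v^-]={}&\lambda^2\big(A(Q_xu,v)+A(Q_xv,u)+[A(x,u),A(x,v)]\big)\\
&+\lambda^3\big((x,u,Q_xv)+(x,v,Q_xu)\big)^+.
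\end{align*}
The first term vanishes by Lemma \ref{jor}$(ii)$. The second one vanishes because both of its summands equal $Q_x(x,u,v)$ by (\ref{comm}).

Let $\Sigma$ be the span of all sandwiches of $\LL$. It is invariant under all automorphisms. Using three values of $\lambda$, we see that $u^-\in\Sigma$ implies $A(x,u)\in\Sigma$ and $(Q_xu)^+\in\Sigma$. Also, $u^+\in\Sigma$ if and only if $u^-\in\Sigma$. We know that $V_3^+\se\Sigma$ and $\ov\g=BV_3$. Hence $\Sigma$ contains $\ov\g^\pm$ and $A(V_1,\ov\g)$. These subspaces generate $\LL$, so Theorem \ref{known}$(iv)$ applies to every finitely generated subalgebra.
\end{proof}

\begin{thm}\label{fg}
Let $G$ be any pro-$2$ group with triality generated by finitely many elements of $M$ and their images under $\r$. Then $\g$ is finitely generated as a restricted Lie algebra.
\end{thm}
\begin{proof}
By Lemmas \ref{bb} and \ref{span}, $\ov\g=\sum_k(J')^kB'V_3$ with $J'\se J$ and $B'\se B$ finite-dimensional. Hence $\ov\g^+$ lies in a finitely generated subalgebra of $\LL$, and $\dim\ov\g<\infty$ by Lemma \ref{sand}. Since $\g$ is positively graded, any graded complement to $I$ generates it as a restricted algebra.
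\end{proof}

\begin{thm}\label{t2} If $q$ is a power of $2$, then the loop $\M(G(m,q))$ is finite.\end{thm}
\begin{proof}
Let $G=G(m,q)$. Choose a finite set of homogeneous generators of the restricted algebra $\g$, and let $\g'$ be the Lie subalgebra that they generate. Every homogeneous element of $\g$ has the form $t(a)$, and $t(a)^{[q]}=0$ because $\vf(a)^q=1$. In particular, all commutators in the generators are ad-nilpotent. By Lemma \ref{engel}, $\g$ satisfies a nontrivial multilinear identity. Hence $\dim\g'<\infty$ by Theorem \ref{known}$(iii)$.

The algebra $\g$ is spanned by the iterated squares of a homogeneous basis of $\g'$, and only finitely many of these are nonzero. So $V$ is finite. Since $\bigcap M_n=1$, we get $|M|=|V|$.
\end{proof}

\section{Loops of exponent $3^s$}\label{three}

We begin with a linear analog of the Bruck--Slaby theorem.

\begin{lem}\label{cml}
Let $U$ be a positively graded $\FF_3$-space with a graded alternating trilinear product $(a,b,c)=A(a,b)c$. Suppose that all $A(a,b)$ are derivations of the product and that $A(a,b)^2=0$. If $U$ is generated by a finite set $Y$ of homogeneous elements, then $\dim U<\infty$.
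\end{lem}
\begin{proof}
Let $J$ be the Lie algebra spanned by the $A(a,b)$. Fix $x\in U$ and put $e_y=A(x,y)$. The operators $e_y$ anticommute, so
\begin{equation}\label{ee}
2e_ye_z=[e_y,e_z]=e_w,\qquad\text{where }w=(x,y,z).
\end{equation}
Thus $e_w$ both commutes and anticommutes with every $e_v$, and $e_we_v=0$.

We show that $e_w$ is a sandwich in the semidirect sum of $J$ and the abelian ideal $U$. For $h=A(a,b)$, we have $[h,e_w]=A(hx,w)+e_{hw}$. Now (\ref{ee}), with $w$ in the role of $x$, gives
$$2e_whe_w=2e_w[h,e_w]=2A(w,x)A(w,hx)=-A(w,e_w(hx))=0,$$
because $e_w(hx)=e_we_ab=0$. Together with $e_w^2=0$, this yields $(\ad e_w)^2=0$. The elements of $U$ are sandwiches as well.

Let $J_1$ be the span of all operators $A(x,(x,y,z))$. Polarizing in $x$, we see that $J_1$ is a graded ideal of $J$. Let $B$ be the unital associative algebra generated by $J$. The derivation rule can be written as
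$$A((x,y,z),v)=A(x,y)A(z,v)+A(y,z)A(x,v)+A(z,x)A(y,v).$$
Hence $B$ is generated by the $A(y,y')$ with $y,y'\in Y$, and $U$ is spanned by $BY$. By (\ref{ee}), a product of $k$ operators $A(\cdot,\cdot)$ is alternating in its $2k$ arguments modulo the ideal $J_1B$. So $\dim B/J_1B<\infty$. By Lemma \ref{span}, $U$ lies in a Lie subalgebra generated by finitely many sandwiches, and Theorem \ref{known}$(iv)$ applies.
\end{proof}

Let $G=G(m,q)$, where $q$ is a power of $3$. The pro-$3$ group $P=G\rtimes\la\r\ra$ is generated by $x_1,\dots,x_m,\r$, and $\s$ inverts these generators. Let $(P_n)$ be the Zassenhaus series of $P$, let $L=\gr P$, and let $r\in L_1$ be the image of $\r$. Then $L_1$ generates $L$ as a restricted Lie algebra, and $\s$ acts on $L_n$ as $(-1)^n$.

Put $G_n=G\cap P_n$, so that $G_n=P_n$ for $n\ge2$. Let $V_n$ be the image of $M\cap G_n$ in $L_n$, and put $V=\bigoplus V_n$. Then $V_n=0$ for even $n$, and the odd part of $L$ is $V\oplus\FF_3r$. For $a\in M\cap G_n$, we have $\vf(a)=[a^\r,\r]\in G_{n+1}$, and the image of this element in $L_{n+1}$ is $\delta a=[a,r]$. In particular, $(\delta a)^{[q]}=0$ for homogeneous $a\in V$, and Lemma \ref{engel} applies with $H_n=H\cap G_n$.

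\begin{lem}\label{id3}
The product $(a,b,c)=[[a,b],c]$ on $V$ is alternating, and its operators satisfy $A(a,b)^2=0$.
\end{lem}
\begin{proof}
Take $a_i\in M\cap G_{n_i}$ for $i=1,\dots,5$, and form $\Gamma=\Gamma_0/\Gamma_1$ as in Lemma \ref{cube}. Since $[G_n,\r]\le G_{n+1}$, the automorphism $\r$ acts trivially on $\Gamma$. By Lemma \ref{tri}$(ii)$, the loop $\M(\Gamma)$ is commutative of exponent $3$, with $y.z=y^{-1}zy^{-1}$. The elements $g^{(U)}$ and $h^{(U')}$ commute in $\Gamma$ whenever $U\cap U'\ne\varnothing$. Hence $\Gamma$ has class at most $5$, and commutators of weight $5$ are multiplicative in each argument.

Write $b_i$ for the image of $a_i^{(\{i\})}$, and put $x=b_1.b_2$, $y=b_3.b_4$, $z=b_5$, and $k=[x,y^{-1}]$. By Lemma \ref{tri}$(iv)$, $k$ acts on $\M(\Gamma)$ as $R_{x,y}$. The element $z^{-1}.z^k=[z,k]^z$ lies in the associator subloop of the loop generated by $x,y,z$. It is therefore fixed by $k$, by Theorem \ref{known}$(v)$. Hence $[z,k,k]=1$. Expanding this equality and using Lemma \ref{cube}, we obtain in $L$
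$$\sum A(a_i,a_j)A(a_{i'},a_{j'})a_5=0,$$
where the sum is over the four choices of $\{i,i'\}=\{1,2\}$ and $\{j,j'\}=\{3,4\}$. This identity is multilinear, so it holds on $V$, and it gives $4A(a,b)^2=0$.

Now repeat the construction with three indices, $x=b_1.b_2$, and $y=b_3$. Since $R_{x,y}$ fixes $x$, we have $[x,k]=1$, which gives $[a_1,[a_2,a_3]]+[a_2,[a_1,a_3]]=0$. So the product is alternating.
\end{proof}

\begin{thm}\label{t3} If $q$ is a power of $3$, then the loop $\M(G(m,q))$ is finite.\end{thm}
\begin{proof}
Let $L'$ be the Lie subalgebra generated by $L_1$, and put $U=V\cap L'$. The ideal of $L'$ generated by $x_1,\dots,x_m$ is
$$I=U+[U,U]+\delta U.$$
Since $r^{[3]}=0$, it is generated as a Lie algebra by the elements $x_i$, $\delta x_i$, and $[\delta x_i,r]$, the last of which lie in $U$.

The subalgebra $K=U+[U,U]$ is an ideal of $I$, and $I/K$ is generated by the images of the $\delta x_i$. Every homogeneous element of $I/K$ is the image of some $\delta a$ with $a$ homogeneous, so it is ad-nilpotent. The derived algebra of $I/K$ is spanned by such images with $\deg a\ge3$, so it satisfies the identity of Lemma \ref{engel}. Thus $I/K$ satisfies a polynomial identity, and it is finite-dimensional by Theorem \ref{known}$(iii)$.

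Choose a chain of graded subalgebras $I=K_0\supset\cdots\supset K_l=K$ in which $K_{j+1}$ is an ideal of $K_j$ and $K_j=K_{j+1}\oplus\FF_3\delta a_j$, with $a_j$ homogeneous. If $K_j$ is generated by $\delta a_j$ and a finite set $Z\se K_{j+1}$, then $K_{j+1}$ is generated by the sets $(\ad\delta a_j)^iZ$ with $0\le i<q$. Hence $K$ is finitely generated. It is then generated by finitely many homogeneous elements of $U$, and these generate $U$ under the ternary product. By Lemmas \ref{id3} and \ref{cml}, $\dim U<\infty$.

Finally, $V$ is spanned by the elements $c^{[3^j]}$, where $c$ runs over a homogeneous basis of $U$. Each $c$ is represented by an element of $M$, so $c^{[q]}=0$. Thus $V$ is finite, and $|M|=|V|$.
\end{proof}

\section{Loops of arbitrary exponent}\label{red}

Let $M$ be a finite Moufang loop of exponent $e$ generated by $x_1,\dots,x_m$. Choose a finite group $G=[G,S]$ with $\M(G)=M$. It is generated by the $x_i$ and $x_i^\r$. In this section, {\em bounded} means bounded in terms of $m$ and $e$.

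We use the language of reflections, as in \cite{hal}. Put $\wt G=G\rtimes S$, let $\s_1,\s_2,\s_3$ be the involutions of $S$, and call their conjugates in $\wt G$ {\em reflections}. They form three {\em classes} $\s_i^G$. The group $\wt G$ is generated by the $m+2$ reflections $\s$, $\s^\r$, $x_i\s$. By triality, two reflections from different classes generate a subgroup isomorphic to $S$. We call such a subgroup a {\em line}; the group $G$ has triality with respect to every line. The product of two reflections from the same class is conjugate to an element of $M$, so its order divides $e$.

Call a normal $S$-subgroup $X$ of $G$ {\em large} if $|\M(G/X)|$ is bounded. Since $M$ is $m$-generated, it has boundedly many normal subloops of a given bounded index. Hence the intersection of a family of large subgroups, with a common bound, is large.

\begin{lem}\label{ind} Let $X$ be a normal $S$-subgroup of $G$.
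\begin{enumerate}
\item[$(i)$] The map $a\mapsto a^\r[X,\s]$ is a homomorphism of $\M(X)$ onto the group $[X,S]/[X,\s]$. Its kernel lies in $[X,\s_i]$ for $i=1,2,3$.
\item[$(ii)$] If $X$ is large, then $[X,S]$ has bounded index in $G$.
\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ Modulo $[X,\s]$, we have $a\equiv1$ and $a^{-\r^2}\equiv a^\r$. So $(a.b)^\r=a^{-\r^2}b^\r a^{-1}\equiv a^\r b^\r$. Surjectivity follows from Lemma \ref{tri}$(v)$. If $a$ is in the kernel, then $a,a^\r,a^{\r^2}\in[X,\s]$.

$(ii)$ Put $Y=[X,S]$. Replacing $X$ by the normal closure of $Y$ in $G$ changes neither $\M(X)$ nor $Y$, so we may assume that $X$ is this closure. The group $\wt G/X$ is generated by its $3|\M(G/X)|$ reflections, and the kernel of its action on them is central. By Schur's theorem, its derived subgroup has bounded order. Its abelianization has order at most $2$. So $|G:X|$ is bounded, and $X$ has a bounded number of generators.

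The group $X$ is a product of at most $|G:X|$ conjugates of its normal subgroup $Y$. Hence it is a product of boundedly many normal subgroups $[X,d]$, where $d$ is a reflection. Choose $\s_i$ outside the class of $d$. By $(i)$, applied to the line $\la d,\s_i\ra$, the group $[X,d]$ has exponent $e$ modulo $[X,\s_i]\le Y$. Thus $X/Y$ has bounded exponent, and Theorem \ref{known}$(i)$ applies.
\end{proof}

Let $G^2$ be the subgroup generated by all squares, and let $N$ be the kernel of the homomorphism of Lemma \ref{ind}$(i)$ for $X=G^2$. By Lemma \ref{ind}$(ii)$ and Theorem \ref{known}$(i)$, the ratio $|M|/|N|$ is bounded.

\begin{lem}\label{block}
Let $\wt G$ act on a group, and let $T$ be a subgroup of that group which is not $\wt G$-invariant. Suppose that, in every line, either all three reflections normalize $T$, or exactly one does and that one centralizes $T$. Then $N$ centralizes $T$.
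\end{lem}
\begin{proof}
Let $\mathcal F$ be the space of $\FF_2$-valued functions on the reflections whose sum over each line is zero. Let $\mathcal C$ be the subspace of functions that are constant on each class. Take $f\in\mathcal F$ and a reflection $c$. If $d$ is not in the class of $c$, then $f(d^c)=f(d)+f(c)$. If $d$ is in the class of $c$, then using a line through $d$ we deduce that $f(d^c)=f(d)$. So $\wt G$ acts trivially on $\mathcal F/\mathcal C$. As $G$ acts trivially on $\mathcal C$, the subgroup $G^2$ acts trivially on $\mathcal F$.

Now put $f(d)=0$ if $d$ normalizes $T$, and $f(d)=1$ otherwise. Then $0\ne f\in\mathcal F$, so $f$ takes the value $1$ in at least two classes. Hence every $d$ with $f(d)=0$ lies in a line with a reflection that moves $T$, and therefore centralizes $T$. We have $f(\s_i)=0$ for some $i$. All $G^2$-conjugates of $\s_i$ then centralize $T$, and so does $[G^2,\s_i]\supseteq N$.
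\end{proof}

\begin{lem}\label{wt}
Let $E$ be a $\wt G$-module over an algebraically closed field $k$ such that $(1-\s')(1+\r'+\r'^2)$ annihilates $E$ for every line $\la\r',\s'\ra$. Let $Z$ be a diagonalizable subgroup of the image of $G$ that is normalized by a line, and let $\chi$ be a weight of $Z$ on $E$. Then either this line fixes $\chi$, or exactly one of its reflections fixes $\chi$ and that one acts trivially on the weight space $E_\chi$.
\end{lem}
\begin{proof}
Let $0\ne v\in E_\chi$. We take the component in $E_\chi$ of the relation $v(1-\s')(1+\r'+\r'^2)=0$. If the orbit of $\chi$ has length $6$, this gives $v=0$, which is false. If it has length $3$ and $\s'$ fixes $\chi$, this gives $v\s'=v$.

Suppose that the orbit has length $2$. Choose $g\in Z$ such that $\omega=\chi(u)\ne1$ for $u=g^{-1}g^{\s'}$. Since $\r'$ fixes $\chi$, triality gives $\omega^3=1$; in particular, $\operatorname{char}k\ne3$. Write $\r'=\s'\s''$. For $i=0,1,2$, the reflections $(\s')^{g^i}$ and $\s''$ generate a line that contains $u^i\r'$ and whose reflections all move $\chi$. Hence $v(1+\omega^i\r'+\omega^{2i}\r'^2)=0$. Summing over $i$, we get $3v=0$, a contradiction.
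\end{proof}

\begin{thm}\label{fit} The group $G$ has a large nilpotent normal $S$-subgroup.\end{thm}
\begin{proof}
Fix a chief series of $\wt G$ through $G$. The intersection of the subgroups $C_G(W)$, over the factors $W$ below $G$, is nilpotent. So it suffices to show that each $C_G(W)$ is large.

First, let $W$ be nonabelian. If $W$ is not simple, then Theorem \ref{known}$(vi)$, applied to every line, shows that each simple factor of $W$ satisfies the hypothesis of Lemma \ref{block}. Hence $N\se C_G(W)$. If $W$ is simple, then $S$ acts on it nontrivially, because the conjugates of $S$ generate $\wt G$. So $W\cong P\Omega_8^+(q)$. The loop $M(q)$ contains $\mathrm{PSL}_2(q)$ and has exponent $e$. Thus $q$ is bounded, and so is $|G:C_G(W)|$. Intersecting the centralizers of all nonabelian factors, we obtain a large solvable normal $S$-subgroup of $G$.

Now let $W$ be an elementary abelian $p$-group. Put $k=\ov\FF_p$, and let $E$ be an irreducible constituent of $W\otimes k$. The group $\ov G=G/C_G(W)$ acts faithfully on $E$, and its Fitting subgroup $F$ has order prime to $p$. Since $W$ has triality for every line, Lemma \ref{wt} applies to $E$.

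Suppose that some abelian $\wt G$-invariant subgroup of $F$ is not scalar on $E$. Then $\wt G$ permutes its weight spaces transitively, and there are at least two of them. By Lemmas \ref{wt} and \ref{block}, $N$ centralizes all of them, so $N\se C_G(W)$.

We may therefore assume that every abelian $\wt G$-invariant subgroup of $F$ is scalar. In particular, $Z=Z(F)$ is scalar. Also, $F$ has class $c\le2$, for otherwise $\gamma_{c-1}(F)$ would be abelian and noncentral. Thus commutation is a nondegenerate pairing on $F/Z$ with values in $Z\le k^\times$.

Let $A$ be an abelian $S$-subgroup with $Z\le A\le F$. By nondegeneracy, $F$ acts transitively on the characters of $A$ that extend the scalar character of $Z$, so all of them are weights. By Lemma \ref{wt}, each of them is trivial on some $[A,\s_i]$. For a given $i$, the proportion of such characters is at most $1/|\M(A/Z)|$. Therefore,
\begin{equation}\label{le3}
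|\M(A/Z)|\le3.
\end{equation}

We claim that $|\M(F/Z)|\le3e^2$. Suppose otherwise, take $a\in\M(F)\setminus Z$, and put $A=\la Z,a,a^\r\ra$. Then $|F:C_F(A)|\le e^2$, so $C_F(A)/Z$ contains more than three elements of the group $\M(F/Z)=[F/Z,\s]$. By (\ref{le3}), there is $b\in\M(F)\cap C_F(A)$ whose image is not in $\M(A/Z)$. The $S$-subgroup $A_1=\la A,b,b^\r\ra$ is abelian, and the group $\M(A_1/Z)$ properly contains the nontrivial group $\M(A/Z)$. This contradicts (\ref{le3}) for $A_1$.

Thus the centralizer in $F/Z$ of any reflection has index at most $3e^2$. No nontrivial element $gZ$ is fixed by $\wt G$, since $\la g,Z\ra$ would be abelian, invariant and not scalar. Hence $|F/Z|\le(3e^2)^{m+2}$. Let $R$ be the solvable radical of $\ov G$. Then $C_R(F)=Z$, and so
$$|R/Z|\le|\Aut(F/Z)|\cdot|\Hom(F/Z,Z)|$$
is bounded. We have $\M(Z)=1$, and $|\M(\ov G/R)|$ is bounded by the nonabelian case. Hence $|\M(\ov G)|$ is bounded.
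\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the subgroup given by Theorem \ref{fit}, and put $Y=[X,S]$. By Lemma \ref{ind}$(ii)$, $Y$ has bounded index in $G$ and hence a bounded number of generators. It is nilpotent, and $Y=[Y,S]$.

Let $P\ne1$ be a Sylow $p$-subgroup of $Y$. It is a direct factor of $Y$ and is generated by $\M(P)\cup\M(P)^\r$. In particular, $p$ divides $e$. By the Burnside basis theorem, $P$ is generated by a bounded number $m'$ of elements of $\M(P)$ and their images under $\r$. These elements generate the loop $\M(P)$ by Lemma \ref{tri}$(v)$, and this loop has exponent $q$, the $p$-part of $e$. If $p\ge5$, then $|\M(P)|$ is bounded by Theorem \ref{known}$(ii)$. If $p\le3$, then $P$ is a quotient of $G(m',q)$, and $|\M(P)|$ is bounded by Theorems \ref{t2} and \ref{t3}. So $|\M(X)|=|\M(Y)|$ is bounded, and hence so is $|M|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{var}]
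By Theorem \ref{main}, the finite quotients of a finitely generated Moufang loop of exponent $e$ have bounded order. Such a loop has a smallest normal subloop of finite index, so it is finite if it is residually finite. This proves the first claim.

The free loops of the variety generated by all finite Moufang loops of exponent $e$ are residually finite. Hence this variety is locally finite. It also contains every locally finite Moufang loop of exponent $e$.
\end{proof}

\end{document}
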